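\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\newcommand{\T}{\mathcal T}
\newcommand{\ee}{\mathrm e}
\newcommand{\F}{\mathbb F}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Convex combinations of cliques in dense hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{$K_q^r$-decomposition} of an $r$-uniform hypergraph is a set of cliques of size $q$ that covers each edge exactly once. A \emph{fractional} decomposition is a non-negative weighting of such cliques in which each edge receives total weight $1$.

We show that a large $r$-uniform hypergraph on $n$ vertices has a fractional $K_q^r$-decomposition if each set of $r-1$ vertices lies in at most $n/\big(10\binom{50q}{r-1}\big)$ non-edges. Together with a theorem of Henderson and Postle, this proves the hypergraph Nash-Williams conjecture of Glock, K\"uhn and Osthus: subject to divisibility, minimum codegree $(1-c_r/q^{r-1})n$ forces a $K_q^r$-decomposition. For graphs we show that the decomposition threshold of $K_q$ is at most $1-1/((\ee+o(1))q)$.

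We also use a Delta function to show that the decomposition threshold of the tetrahedron $K_4^3$ is at least $8/9$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an \emph{$r$-graph} on $I_n=\{1,\dots,n\}$, that is, a set of $r$-subsets of $I_n$, which are called \emph{edges}. A \emph{clique} of $G$ is a set of vertices all of whose $r$-subsets are edges. In particular, any set of fewer than $r$ vertices is a clique. For $q>r\ge2$, a \emph{$K_q^r$-decomposition} of $G$ is a set of cliques of size $q$ such that each edge lies in exactly one of them. If such a decomposition exists then $G$ is \emph{$K_q^r$-divisible}, meaning that for $0\le i<r$ the number of edges containing any given $i$-set is a multiple of $\binom{q-i}{r-i}$.

The decompositions of complete $r$-graphs are the Steiner systems. Their existence was established by Keevash \cite{Kee}.

\begin{thm}\label{t:Kee}
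For fixed $q>r\ge2$, every sufficiently large complete $r$-graph that is $K_q^r$-divisible has a $K_q^r$-decomposition.
\end{thm}

In this paper we ask how many edges may be missing before this conclusion fails. The \emph{codegree} of an $(r-1)$-set is the number of edges that contain it. The \emph{decomposition threshold} $\delta(q,r)$ is the infimum of those $\alpha$ for which, when $n$ is large enough, every $K_q^r$-divisible $r$-graph on $I_n$ with all codegrees at least $\alpha n$ has a $K_q^r$-decomposition. The study of these numbers goes back to the conjecture of Nash-Williams \cite{NW} that $\delta(3,2)=3/4$.

Glock, K\"uhn, Lo and Osthus \cite{GKLO} showed that there are positive constants $c_r$ and $C_r$ with
\begin{equation}\label{e:GKLO}
1-\frac{C_r\log q}{q^{r-1}}\le\delta(q,r)\le1-\frac{c_r}{q^{2r}}.
\end{equation}
Glock, K\"uhn and Osthus \cite{GKO} predicted that the lower bound has the correct power of $q$. We state their prediction in the form that is known as the hypergraph Nash-Williams conjecture \cite{DLP,HP}.

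\begin{conj}\label{cj:GKO}
For each $r\ge2$ there is $c>0$ such that $\delta(q,r)\le1-c/q^{r-1}$ for all $q>r$.
\end{conj}

A \emph{fractional $K_q^r$-decomposition} of $G$ gives non-negative weights to the cliques of size $q$ so that the cliques through each edge have total weight $1$. Thus it expresses $G$, up to scaling, as a convex combination of cliques. The \emph{fractional threshold} $\delta^*(q,r)$ is defined like $\delta(q,r)$, using fractional decompositions and no divisibility assumption. Barber, K\"uhn, Lo, Montgomery and Osthus \cite{BKLMO} proved that $\delta^*(q,r)\le1-c_r/q^{2r-1}$. Delcourt, Lesgourgues and Postle \cite{DLP} improved the exponent to $r-1+o(1)$. Henderson and Postle \cite{HP} then connected the two thresholds.

\begin{thm}\label{t:HP}
For each $r\ge2$ there is $c>0$ such that, for all $q>r$,
\[\delta(q,r)\le\max\Big\{\delta^*(q,r),\ 1-c\Big/\binom q{r-1}\Big\}.\]
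\end{thm}

It follows that Conjecture~\ref{cj:GKO} holds with the exponent $r-1+\epsilon$ in place of $r-1$, for any $\epsilon>0$. This is the best bound recorded in the recent paper \cite{DHLP2}. In Theorem~\ref{t:frac} we show that
\[\delta^*(q,r)\le1-\frac1{10\binom{50q}{r-1}}\]
for all $q>r\ge2$, and in Corollary~\ref{cy:main} we deduce Conjecture~\ref{cj:GKO}.

For graphs the conjecture was already known. Montgomery \cite{Mon} showed that $\delta^*(q,2)\le1-1/(100q)$, and Glock, K\"uhn, Lo, Montgomery and Osthus \cite{GKLMO} proved the following.

\begin{thm}\label{t:GKLMO}
For all $q\ge3$ we have $\delta(q,2)\le\max\{\delta^*(q,2),\,1-1/(q+1)\}$.
\end{thm}

In Theorem~\ref{t:graph} we replace Montgomery's constant $100$ by $\ee+o(1)$, as $q\to\infty$. Examples of Delcourt, Henderson, Lesgourgues and Postle \cite{DHLP1} show that it cannot be reduced below $(1+\sqrt2)/2$.

The smallest hypergraph clique is the tetrahedron $K_4^3$. The best lower bound that we know of for its threshold is $\delta(4,3)\ge3/4$, due to Piga and Sanhueza-Matamala \cite{PS}. In Theorem~\ref{t:tet} we raise this to $8/9$.

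Our tetrahedron bound draws on the work of Child and Wanless \cite{ChW} on convex combinations of permutation arrays, which builds on \cite{CaW}. They take a sum whose value is known exactly for a model array. They then show that a conclusion drawn from this value survives every perturbation whose total effect is smaller than a fixed gap. For the tetrahedron we use this principle as they do, playing a congruence for a Delta function against a bound on its size. Our argument for Conjecture~\ref{cj:GKO} bears a loose resemblance to it. There the model sum is a power of $5/8$, and we show that it stays positive provided that the perturbations through any one coordinate add up to at most $1/4$.

This second argument owes much to the theory of the Lov\'asz local lemma. The weights that we use for graphs are those of Shearer \cite{She}, and the induction that proves positivity follows a pattern that is standard for independence polynomials (see Scott and Sokal \cite{SS}). The general zero-free region for hypergraph independence polynomials \cite{GMPST} is too small for our purpose, since it is governed by the maximum degree. Our new step is to run the induction over $O(q)$ coordinates, rather than over the $n$ vertices.

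In \S\ref{s:pos} we prove the positivity result and use it to weight the cliques of a dense $r$-graph. These weights are turned into decompositions in \S\ref{s:GKO}. The construction for tetrahedra is in \S\ref{s:tet}.

\section{Positivity of an alternating sum}\label{s:pos}

In this section we construct a random clique of $G$ with the property that any two cliques of equal size are equally likely to be contained in it. Inclusion-exclusion dictates what the probabilities have to be, so the work lies in showing that they are non-negative.

We say that $G$ has \emph{defect at most $\delta$} if each $(r-1)$-set lies in at most $\delta n$ $r$-sets that are not edges. This holds if all codegrees are at least $(1-\delta)n$. Throughout the section, $G$ is an $r$-graph on $I_n$ with defect at most $\delta$, and $N$ is a positive integer such that
\begin{equation}\label{e:budget}
\delta\binom{N-1}{r-1}+\frac Nn\le\frac14.
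\end{equation}
We also fix $p=3/8$.

An \emph{assignment} is a function $x$ from a subset of $I_N$ to $I_n$. We write $|x|$ for the size of its domain, and $x\cup y$ for the union of two assignments with disjoint domains.

\begin{Def}
Each $2$-subset $t$ of $I_N$ carries a \emph{pair test}, of \emph{cost} $\pi_t=1/n$. An assignment fails this test if it is defined on all of $t$ and takes the same value on both elements. Each $r$-subset $t$ of $I_N$ carries an \emph{edge test}, of cost $\pi_t=\delta$. An assignment fails this test if it is defined on all of $t$ and maps $t$ onto an $r$-set that is not an edge. An assignment \emph{passes} every test that it does not fail.
\end{Def}

We use the same letter for a test and its underlying set, although for $r=2$ each pair carries two different tests. An assignment passes all tests if and only if it is injective and its image is a clique. The only other properties of tests that we need are these:
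\begin{itemize}
\item[(T1)] If values are given to all but one element of a test $t$, then at most $\pi_tn$ values for the last element make $t$ fail.
\item[(T2)] For each $i\in I_N$, the tests containing $i$ have total cost at most $1/4$.
\end{itemize}
The first comes from the bound on the defect and the second from \eqref{e:budget}.

\begin{Def}
A \emph{state} $(x,U,\T)$ consists of an assignment $x$, a set $U\subseteq I_N$ disjoint from the domain of $x$, and a set $\T$ of tests, each of which meets $U$. Its \emph{value} is
\[Z(x,U,\T)=\sum_y\Big(-\frac pn\Big)^{|y|},\]
where the sum is over all assignments $y$ whose domain is a subset of $U$ and for which $x\cup y$ passes every test in $\T$.
\end{Def}

If $\T$ is empty then the value is $(1-p)^{|U|}$. The next lemma says that each test perturbs the value by a proportion no larger than its cost. For $W\subseteq U$, let $\T_W$ be the set of tests in $\T$ that are disjoint from $W$, and note that $(x,U\setminus W,\T_W)$ is a state.

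\begin{lemma}\label{l:pos}
Every state $(x,U,\T)$ has the following properties.
\begin{itemize}
\item[(i)] $Z(x,U,\T)>0$.
\item[(ii)] For each $i\in U$,
\[\frac12\le\frac{Z(x,U,\T)}{Z(x,U\setminus\{i\},\T_{\{i\}})}\le\frac45.\]
\item[(iii)] For each test $t\notin\T$ that meets $U$,
\[\big|Z(x,U,\T\cup\{t\})-Z(x,U,\T)\big|\le\pi_t\,Z(x,U,\T).\]
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $|U|$. If $U$ is empty then so is $\T$, the value is $1$, and (ii) and (iii) are vacuous. Suppose that $U\ne\emptyset$ and that the lemma holds for all states with a smaller second component.

We begin with an estimate that will be used twice. Let $W$ be a non-empty subset of $U$ and put $Z_W=Z(x,U\setminus W,\T_W)$, which is positive by induction. For an assignment $y$ with domain exactly $W$, let
\[Y(y)=\sum_z\Big(-\frac pn\Big)^{|z|},\]
summed over the assignments $z$ with domain contained in $U\setminus W$ for which $x\cup y\cup z$ passes every test in $\T$. Let $\T'$ be the set of tests in $\T$ that meet $U\setminus W$. Call $y$ \emph{good} if $x\cup y$ passes every test in $\T\setminus\T'$. These tests do not involve $z$, so $Y(y)=0$ if $y$ is not good, and $Y(y)=Z(x\cup y,U\setminus W,\T')$ if $y$ is good.

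No test in $\T_W$ involves $y$, so $Z(x\cup y,U\setminus W,\T_W)=Z_W$. We can pass from $\T_W$ to $\T'$ by adding tests one at a time, and each added test meets $W$. By the inductive hypothesis (iii), adding $t$ multiplies the value by a number in $[1-\pi_t,1+\pi_t]$. Charge each added test to one of its elements in $W$. By (T2), the tests charged to any one element contribute a factor that is at least $1-1/4$ and at most $\ee^{1/4}<4/3$. Hence
\begin{equation}\label{e:ratio}
(3/4)^{|W|}Z_W\le Y(y)\le(4/3)^{|W|}Z_W\qquad\text{whenever $y$ is good.}
\end{equation}

Now let $i\in U$ and take $W=\{i\}$. An assignment that is not defined at $i$ passes every test containing $i$. Splitting the sum for $Z(x,U,\T)$ according to whether $i$ receives a value, we get
\[Z(x,U,\T)=Z_W-\frac pn\sum_yY(y),\]
where $y$ runs over the $n$ assignments with domain $\{i\}$. Every test in $\T\setminus\T'$ contains $i$. So by (T1) and (T2), at least $3n/4$ of these assignments are good. It follows from \eqref{e:ratio} that
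\[\frac12=1-\frac43\,p\le\frac{Z(x,U,\T)}{Z_W}\le1-\frac9{16}\,p<\frac45.\]
This proves (i) and (ii).

For (iii), take $W=t\cap U$. The difference $Z(x,U,\T)-Z(x,U,\T\cup\{t\})$ is the sum of those terms of $Z(x,U,\T)$ in which $t$ is failed. In any such term all elements of $W$ receive values. The difference is therefore
\[\Big(-\frac pn\Big)^{|W|}\sum_yY(y),\]
where $y$ runs over the assignments with domain $W$ for which $x\cup y$ fails $t$. By (T1) there are at most $\pi_tn^{|W|}$ of these. So \eqref{e:ratio} shows that the difference has absolute value at most
\[\pi_t\,(4p/3)^{|W|}Z_W=\pi_t\,2^{-|W|}Z_W.\]
Finally, removing the elements of $W$ one at a time and applying (ii) at each step gives $2^{-|W|}Z_W\le Z(x,U,\T)$. This proves (iii).
\end{proof}

For $k\ge0$ put
\[f(k)=N(N-1)\cdots(N-k+1)\,(p/n)^k,\]
so that $f(0)=1$, and $f(k)=0$ for $k>N$.

\begin{thm}\label{t:weights}
The cliques $I$ of $G$ can be given weights $w(I)$ such that
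\[0\le w(I)\le f(|I|)\,(4/5)^{N-|I|}\]
and such that $\sum_{I\supseteq A}w(I)=f(|A|)$ for every clique $A$.
\end{thm}

\begin{proof}
Define
\[w(I)=\sum_{K\supseteq I}(-1)^{|K|-|I|}f(|K|),\]
where $K$ runs over cliques. Every subset of a clique is a clique, so
\[\sum_{I\supseteq A}w(I)=\sum_{K\supseteq A}f(|K|)\sum_{A\subseteq I\subseteq K}(-1)^{|K|-|I|}=f(|A|).\]

Let $k=|I|$. If $k>N$ then $w(I)=0$, as required. Otherwise, let $x$ be a bijection from $\{1,\dots,k\}$ to $I$, let $U=\{k+1,\dots,N\}$, and let $\T$ consist of all tests that meet $U$. The assignments $y$ that contribute to $Z(x,U,\T)$ are those for which $x\cup y$ is injective and has a clique $K$ as its image. A given clique $K\supseteq I$ of size $k+j$ arises from exactly $(N-k)(N-k-1)\cdots(N-k-j+1)$ of them. Hence $w(I)=f(k)\,Z(x,U,\T)$. By Lemma~\ref{l:pos}(i), and $N-k$ applications of Lemma~\ref{l:pos}(ii), we have $0<Z(x,U,\T)\le(4/5)^{N-k}$.
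\end{proof}

Taking $A=\emptyset$ shows that $w$ is a probability distribution on the cliques of $G$.

\section{Proof of the Glock-K\"uhn-Osthus conjecture}\label{s:GKO}

The weights in Theorem~\ref{t:weights} cover all edges equally, but a little of the weight falls on cliques with fewer than $q$ vertices. In this section we first show that a small enough loss of this kind does no harm. A passage from nearly exact to exact fractional decompositions also plays a part in \cite{DLP}.

\begin{Def}
Fix $q>r$. An $r$-graph is \emph{$\eta$-coverable} if there are non-negative weights $w(I)$ on its cliques and a number $a>0$ such that every edge $A$ satisfies
\[\sum_{I\supseteq A}w(I)=a\qquad\text{and}\qquad\sum_{I\supseteq A,\ |I|<q}w(I)\le\eta a.\]
\end{Def}

\begin{lemma}\label{l:repair}
Let $G$ be an $r$-graph on $I_n$ and let $L\ge2$ be an integer. Suppose that every $r$-graph obtained from $G$ by deleting at most $\lceil n/L\rceil$ edges through each $(r-1)$-set is $(1/L)$-coverable. Then $G$ has a fractional $K_q^r$-decomposition.
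\end{lemma}

\begin{proof}
Suppose not. By Farkas' lemma there is a real function $g$ on the edges of $G$ that has a negative total, but has a non-negative sum over the edges of each clique of size $q$. By averaging over subsets of size $q$, it also has a non-negative sum over the edges of each larger clique. Let $P$ be the sum of the positive values of $g$ and let $-M$ be the sum of its negative values. Then $P<M$.

Divide the edges into $L$ classes according to the sum of their vertices modulo $L$. Each class has at most $\lceil n/L\rceil$ edges through any $(r-1)$-set. In some class the positive values of $g$ add up to at least $P/L$. Form $G'$ by deleting the edges of that class on which $g$ is positive.

Let $w$ and $a$ witness that $G'$ is $(1/L)$-coverable. For an edge $A$ of $G'$, put $\ell(A)=a^{-1}\sum_{I\supseteq A,\,|I|\ge q}w(I)$, so that $1-1/L\le\ell(A)\le1$. Every clique of $G'$ is a clique of $G$. Therefore
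\[0\le\frac1a\sum_{|I|\ge q}w(I)\sum_{A\subseteq I}g(A)=\sum_{A\in G'}\ell(A)g(A)\le\Big(1-\frac1L\Big)P-\Big(1-\frac1L\Big)M<0,\]
which is a contradiction.
\end{proof}

\begin{thm}\label{t:frac}
Let $q>r\ge2$ and $L=10\binom{50q}{r-1}$. If $n\ge4L$, then every $r$-graph on $I_n$ with defect at most $1/L$ has a fractional $K_q^r$-decomposition. In particular, $\delta^*(q,r)\le1-1/L$.
\end{thm}

\begin{proof}
Let $G$ be such an $r$-graph and put $N=50q$. Suppose that $G'$ is obtained from $G$ by deletions as in Lemma~\ref{l:repair}. Then $G'$ has defect at most $\delta=2/L+1/n$. Since $N\le\binom N{r-1}=L/10$, we have
\[\delta\binom{N-1}{r-1}+\frac Nn\le\Big(\frac2L+\frac1n\Big)\frac L{10}+\frac L{10n}=\frac15+\frac L{5n}\le\frac14.\]
So \eqref{e:budget} holds, and we may take the weights $w$ that Theorem~\ref{t:weights} provides for $G'$. The cliques through each edge have total weight $a=f(r)>0$.

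Fix an edge $A$ and an integer $j$ with $0\le j<q-r$. At most $n^j/j!$ cliques of size $r+j$ contain $A$. Their total weight is at most
\[\frac{n^j}{j!}\,f(r+j)\,(4/5)^{N-r-j}=a\binom{N-r}jp^j(4/5)^{N-r-j}\le a\binom Nj(4/5)^{49q}.\]
Now $\sum_{j\le q}\binom Nj\le(\ee N/q)^q=(50\ee)^q$. Hence $G'$ is $\eta$-coverable for $\eta=(50\ee)^q(4/5)^{49q}$. The same bound on binomial coefficients gives $L\le10(50\ee)^q$. Since $(50\ee)^2(4/5)^{49}<1/3$ and $q\ge3$, we get $\eta L\le10\cdot3^{-q}<1$. Thus $G'$ is $(1/L)$-coverable, and Lemma~\ref{l:repair} applies.
\end{proof}

\begin{cor}\label{cy:main}
Conjecture~$\ref{cj:GKO}$ is true.
\end{cor}

\begin{proof}
Theorem~\ref{t:frac} gives $\delta^*(q,r)\le1-c'/q^{r-1}$, where $c'=(r-1)!/(10\cdot50^{r-1})$. As $\binom q{r-1}\le q^{r-1}$, the result follows from Theorem~\ref{t:HP}.
\end{proof}

One consequence concerns the completion of designs. A \emph{partial Steiner system} is a set of $q$-subsets of $I_n$, called blocks, such that no $r$-set lies in two blocks.

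\begin{cor}
For each $r\ge2$ there is $c>0$ with the following property. Let $q>r$, let $n$ be large enough in terms of $q$, and suppose that the complete $r$-graph on $I_n$ is $K_q^r$-divisible. Then every partial Steiner system with at most $cn/q^r$ blocks through each $(r-1)$-set extends to a Steiner system on $I_n$.
\end{cor}

\begin{proof}
Take $c$ from Conjecture~\ref{cj:GKO}. The uncovered $r$-sets form a $K_q^r$-divisible $r$-graph with all codegrees at least $n-r-(q-1)cn/q^r$. Since $1-(q-1)c/q^r>\delta(q,r)$, this $r$-graph has a $K_q^r$-decomposition when $n$ is large.
\end{proof}

We have made no attempt to optimise the constants in Theorem~\ref{t:frac}. For graphs there is no need to limit the number of coordinates. Feeding Shearer's weights \cite{She} directly into Lemma~\ref{l:repair} then gives a much better constant.

\begin{thm}\label{t:graph}
As $q\to\infty$, both $\delta^*(q,2)$ and $\delta(q,2)$ are at most $1-1/((\ee+o(1))q)$.
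\end{thm}

\begin{proof}
By Theorem~\ref{t:GKLMO} it suffices to consider $\delta^*(q,2)$. Fix $0<\epsilon<1/2$. Let $q$ be large in terms of $\epsilon$, and let $n$ be large in terms of $q$. Let $G$ be a graph on $I_n$ with defect at most $\delta=(1-2\epsilon)/(\ee q)$. We apply Lemma~\ref{l:repair} with $L=q^2$. In any graph $G'$ obtained by the deletions in that lemma, each vertex has at most $D=\lceil\delta n\rceil+\lceil n/L\rceil$ non-neighbours other than itself. Put $\rho=1/(\ee(D+1))$.

For $U\subseteq I_n$ and $0\le s\le\rho$, let $Z_s(U)=\sum_K(-s)^{|K|}$, summed over the cliques $K\subseteq U$ of $G'$. We claim that $Z_s(U)>0$ and that
\begin{equation}\label{e:shearer}
\frac D{D+1}\le\frac{Z_s(U)}{Z_s(U\setminus\{v\})}\le1-s\qquad\text{for all }v\in U.
\end{equation}
We have $Z_s(\emptyset)=1$ and $Z_s(U)=Z_s(U\setminus\{v\})-sZ_s(U')$, where $U'$ is the set of neighbours of $v$ in $U$. The set $U'$ is obtained from $U\setminus\{v\}$ by removing at most $D$ vertices. So by induction $Z_s(U')/Z_s(U\setminus\{v\})$ lies between $1$ and $(1+1/D)^D<\ee$. As $s\ee\le1/(D+1)$, the claim follows.

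For a clique $I$, let $U_I$ be the set of common neighbours of the vertices of $I$, and put
\[w(I)=\sum_{K\supseteq I}(-1)^{|K|-|I|}\rho^{|K|}=\rho^{|I|}Z_\rho(U_I)>0.\]
As in Theorem~\ref{t:weights}, the cliques through an edge $A$ have total weight $a=\rho^2$. Moreover, the binomial theorem and \eqref{e:shearer} give
\[\sum_{I\supseteq A}(1-\epsilon)^{|I|-2}w(I)=\sum_{K\supseteq A}(-\epsilon)^{|K|-2}\rho^{|K|}=aZ_{\epsilon\rho}(U_A)\le a\exp(-\epsilon\rho|U_A|).\]
Now $|U_A|\ge n-2D-2$, so $\rho|U_A|\ge q/(1-\epsilon)$ when $q$ and $n$ are large. Hence
\[\frac1a\sum_{I\supseteq A,\ |I|<q}w(I)\le(1-\epsilon)^{-q}\exp\Big(-\frac{\epsilon q}{1-\epsilon}\Big).\]
Since $-\log(1-\epsilon)<\epsilon/(1-\epsilon)$, the right hand side decays exponentially in $q$, and so is at most $1/L$. Thus $G$ has a fractional $K_q^2$-decomposition, and $\epsilon$ was arbitrary.
\end{proof}

\section{An obstruction to tetrahedron decompositions}\label{s:tet}

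In this section we give a lower bound for $\delta(4,3)$. We define a Delta function that has an even sum on every tetrahedron of a certain dense $3$-graph. We then remove a bounded number of edges so that its total becomes odd. Parity obstructions of a similar flavour were used by Piga and Sanhueza-Matamala \cite{PS} for tight cycles and by Lee \cite{Lee} for spanning Steiner triple systems.

Let $n=9m$, where $m\ge12$ is even and not divisible by $3$. Divide $I_n$ into nine classes of size $m$, labelled by the points of the affine plane $\F_3^2$. Let $G_0$ consist of all triples of vertices except those whose labels are three distinct collinear points.

Order the points of $\F_3^2$ so that $(0,0)<(1,0)<(2,0)$ come first. For points $a<b<c$, let $S(a,b,c)\in\{-1,0,1\}$ be the integer that represents $\det(b-a,\,c-a)\in\F_3$. It is zero exactly when the three points are collinear.

\begin{Def}
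For an edge $A$ of $G_0$, put $\Delta(A)=1$ if the labels of $A$ are distinct points $a<b<c$ with $S(a,b,c)=-1$. Otherwise put $\Delta(A)=0$.
\end{Def}

\begin{lemma}\label{l:delta}
The sum of $\Delta$ over the four edges of any clique of size $4$ in $G_0$ is even.
\end{lemma}

\begin{proof}
If two vertices of the clique have the same label, then the two edges containing both of them have $\Delta=0$, and the other two edges have equal values of $\Delta$. So suppose that the labels are $a<b<c<d$. No three of them are collinear. Since $\det(b-a,\,c-a)=\det(a,b)+\det(b,c)-\det(a,c)$, we have
\[S(b,c,d)-S(a,c,d)+S(a,b,d)-S(a,b,c)\equiv0\pmod3.\]
The left hand side is a sum of four terms, each equal to $\pm1$. It is therefore even and has absolute value at most $4$. Being a multiple of $6$, it must be zero. So exactly two of the four terms are negative, and the product of the four values of $S$ is $1$. Hence an even number of those values equal $-1$.
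\end{proof}

\begin{thm}\label{t:tet}
For $n$ as above there is a $K_4^3$-divisible $3$-graph on $I_n$ that has all codegrees at least $8n/9-14$ and has no $K_4^3$-decomposition. Hence $\delta(4,3)\ge8/9$.
\end{thm}

\begin{proof}
A $3$-graph is $K_4^3$-divisible if its codegrees are even, its vertex degrees are multiples of $3$, and its number of edges is a multiple of $4$. We first check these conditions for $G_0$. Its codegrees are $n-2$ and $n-2-m$, which are both even. Each point of $\F_3^2$ is on four lines, so each vertex has degree $\binom{n-1}2-4m^2\equiv1-1\equiv0\pmod3$. The number of edges is $\binom n3-12m^3$, which is a multiple of $4$ because $8$ divides $n(n-2)$. Also, the total of $\Delta$ over $G_0$ is a multiple of $m^3$, so it is even.

Choose vertices $u_0,u_1,u_2$ with labels $(0,0),(1,0),(2,0)$. Choose a vertex $v_1$ with label $(0,1)$ and distinct vertices $v_2,\dots,v_{12}$ with label $(0,2)$. Let $H$ consist of the $36$ triples $\{u_i,u_j,v_k\}$ with $i<j$, all of which are edges of $G_0$. The codegrees of $H$ lie in $\{0,2,12\}$ and its vertex degrees lie in $\{0,3,24\}$, so $H$ is $K_4^3$-divisible.

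The three edges of $H$ through $v_1$ have $S$-values $1,-1,1$. For $k\ge2$, the three edges through $v_k$ have $S$-values $-1,1,-1$. So the total of $\Delta$ over $H$ is $1+2\cdot11$, which is odd.

Therefore $G=G_0\setminus H$ is $K_4^3$-divisible, has all codegrees at least $n-m-14$, and has an odd total of $\Delta$. By Lemma~\ref{l:delta}, its edges cannot be partitioned into cliques of size $4$.
\end{proof}

We do not know whether $8/9$ is the true value of $\delta(4,3)$. For fixed $r\ge3$, Corollary~\ref{cy:main} and \eqref{e:GKLO} place $1-\delta(q,r)$ between constant multiples of $q^{1-r}$ and $q^{1-r}\log q$. Glock, K\"uhn and Osthus \cite{GKO} wrote their prediction as $\delta(q,r)=1-\Theta_r(q^{1-r})$. Read literally, this also asks for examples that remove the logarithm from \eqref{e:GKLO}. We have not found such examples, and whether they exist remains open.

\end{document}
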